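\documentclass[10pt,fleqn,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Condensation without product measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
\noindent
Rigorous results on condensation in spatially homogeneous particle systems have relied on explicit stationary measures. We establish the transition for a class of systems whose stationary measures are unknown: monotone processes with bounded rates, in which groups of particles jump symmetrically on a torus of any dimension. We give a necessary and sufficient condition for the critical density to be finite, prove the equivalence of ensembles, and show that the excess mass sits on a single site. For the aggregation-chipping model with chipping rate $w$ the critical density is $\sqrt{1+w}-1$ in every dimension, as predicted by Rajesh and Majumdar. Its condensate appears without the delay and the jump found in zero-range processes, and for $d\ge3$ we bound the critical scale between two powers of the volume. On the infinite lattice we prove that the excess mass follows a system of coalescing random walks, which gives the exact coarsening law.
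\end{abstract}

\section{Introduction}

A conservative particle system condenses if, above a critical density $\rho_c$, a positive fraction of its mass gathers on a vanishing fraction of the sites. The best understood homogeneous example is the zero-range process with jump rates $g(n)\simeq1+b/n^\lambda$ \cite{evans}. With $N$ particles on $L$ sites and $N/L\to\rho>\rho_c$, its bulk converges to the critical state and one site holds the remaining $(\rho-\rho_c)L$ particles \cite{jmp,gss,al}. Armend\'ariz, Grosskinsky and Loulakis \cite{agl} determined how this condensate emerges. The bulk absorbs an excess $N-\rho_cL$ up to a critical scale much larger than $\sqrt L$, and then the maximum jumps discontinuously.

These results start from the fact that the stationary measure is a product measure conditioned on its sum. The same structure underlies later work on other models \cite{cg,bcgj} and on the dynamics of the condensate \cite{agl2,bcl}. Product measures require special algebraic relations between the rates, whereas condensation is expected to be a robust phenomenon. We are not aware of an earlier proof of a condensation transition at finite density, on a finite-dimensional lattice, for a homogeneous conservative system without explicit stationary measures.

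The standard test case is the \emph{chipping model} \cite{kr,mkb}. At rate $1$ the whole pile on a site jumps to a random neighbour and merges with the pile there, and at rate $w$ a single particle does so. The process is not reversible, and no formula for its stationary measures is known. Mean-field theory gives a transition at
\begin{equation}\label{rhoc}
\rho_c=\sqrt{1+w}-1 .
\end{equation}
Rajesh and Majumdar \cite{rm} found an exact relation for the two-point correlations. Combining it with assumptions on the form of the mass distribution in the two phases, they argued that (\ref{rhoc}) holds in every dimension. They also predicted mean-field critical exponents, which corresponds to a critical maximum of order $L^{2/3}$. Coarsening was studied by heuristic and numerical methods in \cite{idb}. The model has a further point of interest. Rafferty, Chleboun and Grosskinsky \cite{rcg} showed, under a regularity assumption, that homogeneous systems with product measures and a finite critical density are never monotone. They pointed to the chipping model as a monotone system that should nevertheless condense.

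In this paper we prove the transition for the chipping model and for a general class of monotone processes containing it. Theorem \ref{th1} identifies the members of the class that condense. It gives the equivalence of ensembles and the law of large numbers for the maximum at every density, including the critical one. Theorem \ref{th2} proves (\ref{rhoc}). Theorem \ref{th3} addresses the question of \cite{agl} for the chipping model and finds a different answer: the mean of the maximum is never less than the excess mass, up to rounding, so the bulk cannot be supersaturated. Theorem \ref{th4} describes the evolution on $\Z^d$ from any ergodic initial state of finite density.

The proofs combine three known tools: the two-point relation of \cite{rm}, the coupling argument of Liggett and Andjel \cite{liggett,andjel}, and the use of an $H^{-1}$ norm as in the theory of hydrodynamic limits \cite{cy,gq}. The main new step is to subtract from the configuration a multiple of a coalescing random walk driven by the same clocks. For the right multiple the $H^{-1}$ norm of the difference has a non-positive asymptotic growth rate. Since a norm cannot become negative the rate must vanish, and this determines both the bulk and the condensate.

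\section{Definitions and results}

\subsection{Monotone mass transport}

Let $d\ge1$, $\ell\ge3$, and let $\Lambda_L=(\Z/\ell\Z)^d$ be the torus with $L=\ell^d$ sites. We write $p(z)=\frac1{2d}\one\{|z|=1\}$ and $\Delta h(z)=\sum_yp(y)\big(h(z+y)-h(z)\big)$.

A \emph{rule} is a function $\theta:\N_0\to\N_0$ with
\begin{equation}\label{rule}
\theta(0)=0,\qquad\theta(n+1)-\theta(n)\in\{0,1\}.
\end{equation}
It specifies how many particles leave a pile of size $n$. Given a finite measure $\Pi$ on the set of rules, we consider the process with generator
\begin{equation}\label{gen}
\Lcal f(\eta)=\sum_{x,y}p(y-x)\int\Big(f\big(\eta+\theta(\eta_x)(\delta_y-\delta_x)\big)-f(\eta)\Big)\Pi(d\theta).
\end{equation}
We assume throughout that the rule $\theta_1(n)=n\wedge1$ has positive weight. The process with $N$ particles on $\Lambda_L$ is then irreducible. We denote its stationary measure by $\mu_{L,N}$, and set $M_L=\max_x\eta_x$.

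Apart from this non-degeneracy assumption, (\ref{gen}) is the general monotone process with kernel $p$ whose total jump rates are bounded and depend only on the departure site. Indeed, let $\Sigma(n,k)$ be the rate at which at least $k\ge1$ particles leave a pile of size $n$. Monotonicity means that $\Sigma(n+1,k+1)\le\Sigma(n,k)\le\Sigma(n+1,k)$ \cite{fgs}. One may then take for $\Pi$ the image of Lebesgue measure on $(0,\sup\Sigma)$ under $s\mapsto\#\{k:\Sigma(\cdot,k)>s\}$.

A pile of size $n$ emits particles at rate $u(n)$ and separates pairs of particles at rate $\kappa(n)$, where
\[
u(n)=\int\theta(n)\,\Pi(d\theta),\qquad\kappa(n)=\int\theta(n)\big(n-\theta(n)\big)\,\Pi(d\theta).
\]
We abbreviate $\nu[u(\eta_0)]$ to $\nu[u]$, and likewise for other functions of one site. The two relevant parameters are
\begin{equation}\label{Dw}
D=\Pi[\theta\mbox{ is unbounded}],\qquad w=\int\sup_n\min\{\theta(n),n-\theta(n)\}\,\Pi(d\theta)\in(0,\infty].
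\end{equation}
When $w<\infty$, a very large pile moves at rate $D$ and sheds particles at rate $w$. The chipping model has $\Pi=\delta_{\rm id}+w\,\delta_{\theta_1}$, so that $D=1$ and the two meanings of $w$ agree. Zero-range processes with bounded non-decreasing rates have $D=0$.

We construct the process, on $\Lambda_L$ or on $\Z^d$, from independent Poisson clocks on the directed edges $(x,y)$, marked by rules, with intensity $p(y-x)\,dt\,\Pi(d\theta)$. The same clocks drive a system of \emph{markers}: when a clock with an unbounded rule rings on $(x,y)$, all markers at $x$ jump to $y$. Unless stated otherwise we start with one marker per site, and $\zeta_x(t)$ is the number of markers at $x$ at time $t$. The markers are coalescing random walks of rate $D$, and they do not influence the particles.

\subsection{Main results}

\begin{theorem}\label{th1}
{\bf (Condensation transition)}

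\noindent There exist $\rho_c\in(0,\infty]$ and, for each finite $\rho\in[0,\rho_c]$, a translation invariant stationary measure $\nu_\rho$ on $\Z^d$ with mean $\rho$, such that the following holds.

\noindent a) $\rho_c<\infty$ if and only if $D>0$ and $w<\infty$. In that case $\rho_c$ is the only solution of
\begin{equation}\label{crit}
D\rho+\nu_\rho[u]=w .
\end{equation}
b) If $L\to\infty$ and $N/L\to\rho<\infty$, then $\mu_{L,N}[f]\to\nu_{\rho\wedge\rho_c}[f]$ for every bounded cylinder function $f$.

\noindent c) In the same limit
\begin{equation}\label{lln}
\frac{M_L}L\longrightarrow(\rho-\rho_c)^+\quad\mbox{in $\mu_{L,N}$-probability.}
\end{equation}
The other large piles carry no mass: if $x^*$ is a site where the maximum is attained, then
\begin{equation}\label{ui}
\lim_{K\to\infty}\limsup_{L\to\infty}\ \mu_{L,N}\Big[\frac1L\sum_{x\ne x^*}(\eta_x-K)^+\Big]=0 .
\end{equation}
\end{theorem}

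For the chipping model equation (\ref{crit}) can be solved without knowing $\nu_\rho$.

\begin{theorem}\label{th2}
{\bf (Phase diagram of the chipping model)}

\noindent For the chipping model in any dimension $\rho_c=\sqrt{1+w}-1$, and
\[
\nu_\rho[\eta_0>0]=\frac{\rho(w-\rho)}{w(1+\rho)}\qquad\mbox{for }0\le\rho\le\rho_c .
\]
\end{theorem}

The next result concerns excess masses of any size, in particular subextensive ones.

\begin{theorem}\label{th3}
{\bf (Onset of condensation in the chipping model)}

\noindent Let $N_c=\lceil\rho_cL\rceil$, and let $m_L=\mu_{L,N_c}[M_L]$ be the mean of the critical maximum.

\noindent a) In any dimension $m_L=o(L)$, and for all $L$ and $N$
\begin{equation}\label{onset}
\mu_{L,N}[M_L]\ge N-N_c,\qquad\mu_{L,N}\Big[\big|M_L-(N-N_c)^+\big|\Big]\le2m_L .
\end{equation}
In particular $M_L/(N-\rho_cL)\to1$ in probability whenever $N-\rho_cL\gg m_L$.

\noindent b) For $d\ge3$ there is a constant $C=C(d,w)$ such that
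\begin{equation}\label{window}
C^{-1}L^{\min\{\frac12,\,1-\frac2d\}}\le m_L\le C\,L^{\frac23+\frac2{3d}}(\log L)^{\frac13}.
\end{equation}
\end{theorem}

Our last theorem splits the evolving system into a stationary fluid and an explicit condensed part.

\begin{theorem}\label{th4}
{\bf (Coarsening)}

\noindent Let $D>0$ and $w<\infty$. Start the process on $\Z^d$ from a translation invariant ergodic law with mean $\rho<\infty$. Let $\eta^*$ be the process driven by the same clocks and started independently from $\nu_{\rho\wedge\rho_c}$. Then
\begin{equation}\label{coarse}
\lim_{t\to\infty}\E\,\big|\eta_0(t)-\eta^*_0(t)-(\rho-\rho_c)^+\zeta_0(t)\big|=0 .
\end{equation}
\end{theorem}

Let $q_t=\P[\zeta_0(t)>0]$. We write $a_t\simeq b_t$ if $a_t/b_t\to1$. By \cite{bg},
\begin{equation}\label{qt}
q_t\simeq\frac1{\sqrt{\pi Dt}}\ \ (d=1),\qquad q_t\simeq\frac{\log t}{\pi Dt}\ \ (d=2),\qquad q_t\simeq\frac1{\gamma_dDt}\ \ (d\ge3),
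\end{equation}
where $\gamma_d$ is the probability that simple random walk never returns to its starting point.

\begin{corollary}\label{cor}
Let $D>0$ and $w<\infty$.

\noindent a) Every translation invariant stationary measure on $\Z^d$ with finite mean is a mixture of the $\nu_\rho$, $\rho\le\rho_c$.

\noindent b) If $\rho>\rho_c$ in Theorem \ref{th4}, then for all $x>0$
\[
\lim_{t\to\infty}\frac1{q_t}\,\P\Big[\eta_0(t)>\frac{(\rho-\rho_c)\,x}{q_t}\Big]=\begin{cases}e^{-\pi x^2/4}&\mbox{if }d=1,\\ e^{-x}&\mbox{if }d\ge2.\end{cases}
\]
\end{corollary}

\subsection{Discussion of the main results}

Equation (\ref{crit}) is a mass balance for a very large pile. It loses mass at rate $w$, sweeps up mass at rate $D\rho$ and receives mass at rate $\nu_\rho[u]$. This reasoning ignores the correlations between the pile and its surroundings, which are strong in low dimensions. Theorem \ref{th1} shows that it is nevertheless exact. The criterion $D>0$, $w<\infty$ involves no algebraic relation between the rates. For example, a zero-range process with bounded non-decreasing rates never condenses, but it does so as soon as whole piles are allowed to jump at some positive rate.

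Theorem \ref{th3} should be compared with \cite{agl}. For the zero-range process with $\lambda=1$ and $b>3$ the critical maximum is of order $L^{1/(b-1)}$. It stays of that order until the excess mass reaches the much larger scale $\sqrt{L\log L}$. In the chipping model there is no such intermediate range, and the critical maximum itself sets the scale beyond which the excess is condensed. For $d\ge4$ this scale is at least of order $\sqrt L$, which exceeds the maximum of $L$ independent variables of finite variance.

We do not determine the critical exponent. The upper bound in (\ref{window}) approaches the predicted value $2/3$ as $d\to\infty$, but the lower bound does not match it, and for $d\le2$ we only prove $m_L=o(L)$. Symmetry of the jumps is used throughout. The proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}\,a) apply without change to any symmetric irreducible kernel $p$ of finite range.

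\section{Proofs}

Constants $C$ may change from line to line. We use the following standard features of the construction. The state of a finite set at time $t$ is determined by the clocks and the initial state in a random finite set, whose diameter has exponential tails. Hence the process on $\Z^d$ is defined for every initial configuration, and bounded initial data have moments that are locally bounded in time. Local limits of stationary laws on growing tori, or of averages over growing times, are stationary on $\Z^d$.

By (\ref{rule}) each ring acts by an order preserving map that conserves mass. For two copies driven by the same clocks it therefore cannot increase $\sum_x(\eta_x-\eta'_x)^+$. In particular $\mu_{L,N}$ is stochastically increasing in $N$, and
\begin{equation}\label{contr}
t\mapsto\E\big(\eta_0(t)-\eta'_0(t)\big)^+\quad\mbox{is non-increasing}
\end{equation}
if the pair is translation invariant with finite means.

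\subsection{Preliminaries}

Suppose that $w<\infty$. Put $e_\theta(n)=\theta(n)$ if $\theta$ is bounded and $e_\theta(n)=n-\theta(n)$ otherwise. This is the number of particles that a ring separates from the markers on their site. For $\Pi$-almost every $\theta$ it increases in $n$ to the supremum in (\ref{Dw}). With $e(n)=\int e_\theta(n)\,\Pi(d\theta)$ and $v(n)=u(n)-Dn$ we obtain
\begin{equation}\label{basic}
0\le e(n)\le w,\qquad|v(n)|\le w,\qquad\kappa(n)\le wn,\qquad\kappa(n)/n\to w .
\end{equation}
The last limit also holds when $w=\infty$, because $\theta(n-\theta)\ge\frac n2\min\{\theta,n-\theta\}$.

For $c=0$ and a stationary law, the next lemma is the two-point relation of \cite{rm} written for general rules.

\begin{lemma}\label{pair}
Let $c\in\R$, with $c=0$ if $w=\infty$, and set
\[
\xi_x=\eta_x-c\zeta_x,\qquad U_x=u(\eta_x)-cD\zeta_x,\qquad K_x=\kappa(\eta_x)-c\,\zeta_x\,e(\eta_x).
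\]
a) On the torus, for any configuration of markers and any even function $h$,
\begin{equation}\label{path}
\Lcal\sum_{x,y}h(x-y)\xi_x\xi_y=2\sum_{x\ne y}\Delta h(x-y)\,U_x\xi_y+2\Delta h(0)\sum_xK_x .
\end{equation}
b) On the torus or on $\Z^d$, for bounded translation invariant initial data, $\Gamma_t(z)=\E[\xi_0(t)\xi_z(t)]$ satisfies
\begin{equation}\label{evol}
\partial_t\Gamma_t=2\Delta F_t,\qquad F_t(z)=\begin{cases}\frac12\E[\xi_0U_z+\xi_zU_0]&\mbox{if }z\ne0,\\ \E K_0&\mbox{if }z=0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
A ring on $(x,x')$ moves the amount $j=\theta(\eta_x)-c\zeta_x\one\{\theta\mbox{ unbounded}\}$ of $\xi$. This changes the double sum by
\[
2j\sum_y\big(h(x'-y)-h(x-y)\big)(\xi_y-j\delta_{xy}).
\]
Since $\int j\,d\Pi=U_x$ and $\int j(\xi_x-j)\,d\Pi=K_x$, we get (\ref{path}). For finitely supported $h$, translation invariance shows that $\partial_t\sum_zh(z)\Gamma_t(z)$ is the mean rate of change caused by the rings with $x=0$. This equals $2\sum_z\Delta h(z)F_t(z)$, and (\ref{evol}) follows because $\Gamma_t$ and $F_t$ are even.
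\end{proof}

Under $\mu_{L,N}$ and with $c=0$, the function $F$ is harmonic on the torus and hence constant:
\begin{equation}\label{flat}
\tfrac12\,\mu_{L,N}\big[\eta_0u(\eta_z)+\eta_zu(\eta_0)\big]=\mu_{L,N}[\kappa]\qquad\mbox{for all }z\ne0 .
\end{equation}

For $\alpha>0$ let $\pi_\alpha$ be the law of the rate one random walk, started at $0$, at an independent exponential time of rate $\alpha$. It satisfies $\Delta\pi_\alpha=\alpha(\pi_\alpha-\delta_0)$, and its Fourier transform is $\alpha/(\alpha+1-\hat p)$. Under a translation invariant law on $\Z^d$ with finite mean, let $\bar\eta$ be the spatial density given by the ergodic theorem. By the mean ergodic theorem $\sum_z\pi_\alpha(z)\eta_z\to\bar\eta$ in $L^1$ as $\alpha\to0$.

We write $\mathcal I$ for the set of translation invariant stationary laws on $\Z^d$ with finite mean.

\begin{lemma}\label{stat}
a) For each $r\ge0$ there is at most one $\nu_r\in\mathcal I$ with $\bar\eta=r$ almost surely. Let $\Rcal$ be the set of $r$ for which it exists. Every law in $\mathcal I$ is a mixture of the $\nu_r$. For $r\le r'$ in $\Rcal$ there is a translation invariant coupling of $\nu_r$ and $\nu_{r'}$ that is stationary under common clocks, and every such coupling has $\eta\le\eta'$.

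\noindent b) The function $\Phi(r)=\nu_r[u]$ is strictly increasing on $\Rcal$, and $\nu_r[\eta_0=0]>0$.

\noindent c) If $\nu\in\mathcal I$ has mean $r$, then $\nu[\kappa]\ge r\,\nu[u]$. Equality implies $r\in\Rcal$ and $\nu=\nu_r$.
\end{lemma}

\begin{proof}
a) We follow \cite{liggett,andjel}. Take two laws in $\mathcal I$ with almost sure densities $r\le r'$. Run both with common clocks, starting from their product. The time averages are tight, and any limit is a stationary translation invariant coupling. Under such a coupling the quantity (\ref{contr}) is constant, so almost surely no ring reduces $\sum_x(\eta_x-\eta'_x)^+$.

Suppose that $\eta_x>\eta'_x$ and $\eta_y<\eta'_y$ with positive probability, and fix a self-avoiding path from $x$ to $y$. With positive probability a finite sequence of $\theta_1$-rings sweeps all particles on the path to $y$ in both copies, while no other ring touches the path. This replaces the sum of $(\eta-\eta')^+$ over the path by the positive part of the sum of $\eta-\eta'$, which is strictly smaller. Hence almost surely $\eta\le\eta'$ or $\eta\ge\eta'$. On the second event the ergodic theorem and $r\le r'$ force $\eta=\eta'$. Taking $r=r'$ gives uniqueness.

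Under $\nu\in\mathcal I$ the mean number of particles that cross the boundary of a box per unit time is of the order of its surface. So $\bar\eta$ is conserved, and the conditional laws of $\nu$ given $\bar\eta$ belong to $\mathcal I$. This gives the mixture.

b) Let $r<r'$. In the ordered stationary coupling $\eta_0<\eta_0'$ has positive probability. Rings of type $\theta_1$ lead from this event to $\{\eta_0=0<\eta'_0\}$, which therefore has positive probability too. Since $u$ is non-decreasing and $u(1)>u(0)$, we get $\Phi(r)<\Phi(r')$. The same rings show that $\nu_r[\eta_0=0]>0$.

c) Define $F:\Z^d\to[0,\infty]$ as in (\ref{evol}), with $c=0$ and expectations under $\nu$. Second moments may be infinite, but we claim that
\begin{equation}\label{super}
\sum_yp(y)F(z+y)\le F(z)\qquad\mbox{for all }z .
\end{equation}

Let $z\ne0$. Each ring changes $s=\eta_0\eta_z$ to $s-s_-+s_+$, where $s_-$ counts the pairs of particles at $(0,z)$ that it destroys and $s_+$ those that it creates. The mean rate of destruction is $2F(z)$. The mean rate of creation is $2\sum_yp(y)F(z+y)$, where the term with $z+y=0$ comes from splitting a pile between $0$ and $z$. The change of $s\wedge k$ is at least
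\[
-s_-+\big[(s-s_-+s_+)\wedge k-(s-s_-)\wedge k\big].
\]
The bracket is non-negative and increases to $s_+$ as $k\to\infty$. Stationarity and monotone convergence give (\ref{super}).

For $z=0$ let $f_k(s)=s^2$ for $s\le k$ and $f_k(s)=2ks-k^2$ for $s>k$. Then
\[
b_k(a,a'):=f_k(a+a')-f_k(a)-f_k(a')=2\int_0^a\!\!\int_0^{a'}\one\{s+s'<k\}\,ds'\,ds
\]
increases to $2aa'$. A jump of $j$ particles from $0$ to $y$ changes $f_k(\eta_0)+f_k(\eta_y)$ by $b_k(j,\eta_y)-b_k(j,\eta_0-j)$. Both terms are integrable because $f_k$ is Lipschitz. By stationarity and translation invariance they have the same mean rate. Letting $k\to\infty$ gives equality in (\ref{super}).

Iterating (\ref{super}) gives $F(0)\ge\sum_z\pi_\alpha(z)F(z)$. We let $\alpha\to0$ and use Fatou's lemma:
\[
\nu[\kappa]\ge\liminf_{\alpha\to0}\nu\Big[u(\eta_0)\sum_{z\ne0}\pi_\alpha(z)\eta_z\Big]\ge\nu\big[\bar\eta\,u(\eta_0)\big]=\nu\big[\bar\eta\,\Phi(\bar\eta)\big]\ge r\,\nu[u].
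\]
The last step is Chebyshev's association inequality. By b) it is strict unless $\bar\eta$ is constant.
\end{proof}

Finally let $D>0$ and $w<\infty$, and consider the process on $\Z^d$ with bounded translation invariant initial data of mean $\rho$. Let $H_t(z)$ be the probability that the markers from $0$ and $z$ have met by time $t$, and set
\[
a_t=\sum_zH_t(z)=\E\,\zeta_0(t)^2\le1+2Dt .
\]
We have $H_t(0)=1$, and $\partial_tH_t(z)=2D\Delta H_t(z)\ge0$ for $z\ne0$. Since $\Delta H_t$ sums to zero, $\partial_ta_t=D\sum_z|\Delta H_t(z)|$. By (\ref{basic}) and $U_x=D\xi_x+v(\eta_x)$, the function $f_t=F_t-D\Gamma_t\one\{z\ne0\}$ is bounded in absolute value by $w(\rho+|c|)$. Equation (\ref{evol}) gives $\partial_s\sum_zH_{t-s}\Gamma_s=2\sum_z f_s\,\Delta H_{t-s}$, and therefore
\begin{equation}\label{duh}
\Big|\Gamma_t(0)-\sum_zH_{t-s}(z)\Gamma_s(z)\Big|\le\frac{2w(\rho+|c|)}D\,a_{t-s},\qquad0\le s\le t .
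\end{equation}
In particular second moments grow at most linearly in time.

\subsection{The condensation transition}

The following proposition is the main step for both the stationary and the time dependent results.

\begin{proposition}\label{main}
Let $D>0$ and $w<\infty$. Consider a sequence of systems, either on tori with $L\to\infty$ or all on $\Z^d$. Suppose that each has bounded translation invariant initial data, and that the means tend to $\rho$. Observe each system at an independent exponential time of rate $\eps$, where $\eps\to0$ along the sequence, and assume that
\begin{equation}\label{hyp}
\sum_z\pi_{\delta\eps}(z)\,\Cov\big(\eta_0(0),\eta_z(0)\big)\to0\qquad\mbox{for every }\delta>0 .
\end{equation}
Suppose that the observed law of $\eta$ converges locally to a law $\nu$ with mean $r$, and put $c=\rho-r\ge0$. Then

\noindent i) $r\in\Rcal$, $\nu=\nu_r$ and $\nu_r[\kappa]=r\,\Phi(r)$;

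\noindent ii) $\E(\eta_0-c\zeta_0)^2=o(\E\zeta_0^2)$;

\noindent iii) $Dr+\Phi(r)\le w$, with equality if $c>0$.
\end{proposition}

The means are bounded, so every subsequence has a further subsequence along which $\nu$ exists, and $\nu\in\mathcal I$.

\begin{proof}
All expectations refer to the observation time. Fix $\delta>0$, write $\pi=\pi_{\delta\eps}$, and note that $\pi(0)\to0$. For jointly translation invariant fields define
\[
[\xi,\xi']_\delta=\sum_z\pi(z)\,\Cov(\xi_0,\xi'_z).
\]
The Fourier transform of $\pi$ shows that this form is symmetric and positive semidefinite, and that
\begin{equation}\label{mono}
\delta\mapsto\delta^{-1}[\xi,\xi]_\delta\quad\mbox{is non-increasing.}
\end{equation}
For the field $v_x=v(\eta_x)$ we have $[v,v]_\delta\le w^2$.

\medskip\noindent\emph{Step 1: the balance equation.} For the moment let $c$ be any real number and $\xi=\eta-c\zeta$. The Laplace transform of (\ref{evol}) reads $\eps(\Gamma-\Gamma_0)=2\Delta F$. We sum this against $\pi$. Since $\E\xi_0$ is conserved, (\ref{hyp}) gives
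\[
\frac1{2\delta}[\xi,\xi]_\delta=\sum_z\pi(z)F(z)-F(0)+o(1).
\]
Here $\sum_z\pi(z)F(z)=\sum_z\pi(z)\E[\xi_0U_z]+\pi(0)\,\E[K_0-\xi_0U_0]$. Inserting $U=D\xi+v$ we obtain
\begin{equation}\label{bal}
\begin{split}
&\Big(\frac1{2\delta}-D\Big)[\xi,\xi]_\delta+D\pi(0)\,\E\xi_0^2-[\xi,v]_\delta\\
&\qquad=\E\xi_0\,\big(D\,\E\xi_0+\E v_0\big)-\E\kappa(\eta_0)+c\,\E[\zeta_0e(\eta_0)]+o(1).
\end{split}
\end{equation}
This is an identity between polynomials in $c$. By (\ref{basic}) the term $o(1)$ is affine in $c$, with coefficients that tend to zero.

\medskip\noindent\emph{Step 2: the bulk.} Now take $c=\rho-r$, so that $\E\xi_0\to r$. It suffices to argue along a subsequence on which $\E[\zeta_0e(\eta_0)]\to\bar e$. Since $\E\zeta_0=1$ we have $\bar e\le w$. The function $v$ is bounded and $\kappa(n)-wn=o(n)$, so $\E v_0\to\nu[v]$ and $\E\kappa(\eta_0)\to\nu[\kappa]+wc$. The right hand side of (\ref{bal}) therefore tends to $-\beta$, where
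\[
\beta=\big(\nu[\kappa]-r\,\nu[u]\big)+c\,(w-\bar e).
\]
Both terms are non-negative, the first by Lemma \ref{stat}\,c), and neither depends on $\delta$.

For $\delta\le1/(4D)$ and $y=[\xi,\xi]_\delta$, the Cauchy--Schwarz inequality turns (\ref{bal}) into
\begin{equation}\label{yy}
\frac y{4\delta}-w\sqrt y\le-\beta+o(1).
\end{equation}
The left hand side is at least $-\delta w^2$. As $\delta$ is arbitrary, $\beta=0$. Lemma \ref{stat}\,c) now gives i), and we also learn that
\begin{equation}\label{ebar}
\bar e=w\quad\mbox{if }c>0 .
\end{equation}

\medskip\noindent\emph{Step 3: the excess mass.} By (\ref{yy}), $\limsup\delta^{-1}[\xi,\xi]_\delta\le16\delta w^2$ for all small $\delta$. In view of (\ref{mono}) this forces $[\xi,\xi]_\delta\to0$ for every $\delta>0$. Returning to (\ref{bal}), we have
\begin{equation}\label{small}
[\xi,\xi]_\delta\to0\quad\mbox{and}\quad\pi(0)\,\E\xi_0^2\to0\qquad\mbox{for every }\delta>0 .
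\end{equation}
The coefficient of $c^2$ in (\ref{bal}) is the exact relation
\begin{equation}\label{zz}
\Big(\frac1{2\delta}-D\Big)[\zeta,\zeta]_\delta+D\pi(0)\,\E\zeta_0^2=D .
\end{equation}
For $\delta=1/(2D)$ it says that $\pi(0)\,\E\zeta_0^2=1$, and ii) follows.

\medskip\noindent\emph{Step 4: the critical condition.} Differentiating (\ref{bal}) in $c$ gives
\[
\Big(\frac1\delta-2D\Big)[\xi,\zeta]_\delta+2D\pi(0)\,\E[\xi_0\zeta_0]-[\zeta,v]_\delta=2Dr+\nu[v]-\bar e+o(1).
\]
For $\delta\le1/(4D)$, (\ref{zz}) yields $[\zeta,\zeta]_\delta\le4D\delta$ and $\pi(0)\,\E\zeta_0^2\le1$. By Cauchy--Schwarz and (\ref{small}) the first two terms on the left tend to zero, while $|[\zeta,v]_\delta|\le2w\sqrt{D\delta}$. Letting $\delta\to0$ we find $Dr+\Phi(r)=2Dr+\nu[v]=\bar e$. Together with $\bar e\le w$ and (\ref{ebar}) this is iii).
\end{proof}

\subsubsection{Proof of Theorem \ref{th1}}

\noindent\emph{The case $D>0$, $w<\infty$.} We apply Proposition \ref{main} with initial laws $\mu_{L,N}$, so that the observed law of $\eta$ is $\mu_{L,N}$ as well. For fixed $L$ the measure $\pi_\alpha$ becomes uniform as $\alpha\to0$, and $\sum_z\Cov(\eta_0,\eta_z)=0$. We can thus choose $\eps=\eps_L\to0$ so small that $\sum_z\pi_\alpha(z)\Cov(\eta_0,\eta_z)\le1/L$ for all $\alpha\le\sqrt\eps$, which gives (\ref{hyp}). By taking $\eps$ smaller still, all markers are on one site at the observation time with probability tending to one.

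Take first $\rho>w/D$ and any convergent subsequence. Then iii) gives $r\le w/D<\rho$, and hence $Dr+\Phi(r)=w$. By Lemma \ref{stat}\,b) this equation has no other root in $\Rcal$. We call the root $\rho_c$. For general $\rho$, iii) says that $r\le\rho_c$, and that $r=\rho$ or $r=\rho_c$. Since also $r\le\rho$, in every application of Proposition \ref{main} we have
\begin{equation}\label{rr}
r=\rho\wedge\rho_c,\qquad c=(\rho-\rho_c)^+ .
\end{equation}
This shows that $[0,\rho_c]\subset\Rcal$, and proves (\ref{crit}) and b).

Since $\E\zeta_0^2\le L$, assertion ii) gives $\E\sum_x(\eta_x-c\zeta_x)^2=o(L^2)$. So $\max_x|\eta_x-c\zeta_x|/L\to0$ in probability, which implies (\ref{lln}). Finally,
\[
\mu_{L,N}\big[(\eta_0-K)^+\big]=\frac NL-\mu_{L,N}[\eta_0\wedge K]\longrightarrow c+\nu_r\big[(\eta_0-K)^+\big].
\]
By (\ref{lln}) the site $x^*$ accounts for the term $c$, and (\ref{ui}) follows.

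\medskip\noindent\emph{The remaining cases.} Let $\nu\in\mathcal I$ be a limit point of $\mu_{L,N}$, with mean $r\le\rho$. Averaging (\ref{flat}) over $z\ne0$ gives
\begin{equation}\label{av}
\mu_{L,N}[\kappa]\le\frac N{L-1}\,\mu_{L,N}[u].
\end{equation}

If $w=\infty$, then $\kappa(n)/n\to\infty$ while $u(n)\le Cn$. So $\eta_0$ is uniformly integrable, $r=\rho$, and Fatou's lemma gives $\nu[\kappa]\le r\,\nu[u]$.

If $w<\infty$ and $D=0$, then $u\le w$, and (\ref{av}) becomes $\nu[\kappa]+w(\rho-r)\le\rho\,\nu[u]$ in the limit. With Lemma \ref{stat}\,c) this gives $(\rho-r)(w-\nu[u])\le0$. But $\nu[u]<w$, because empty sites have positive probability. So again $r=\rho$ and $\nu[\kappa]\le r\,\nu[u]$.

In both cases Lemma \ref{stat}\,c) shows that $\nu=\nu_\rho$. Convergence of the means implies uniform integrability, which gives c) with $\rho_c=\infty$. \qed

\subsection{The chipping model}

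Here $D=1$, $e(n)=v(n)=w\one\{n>0\}$ and $\kappa(n)=w(n-1)^+$.

\subsubsection{Proof of Theorem \ref{th2}}

Let $\rho\le\rho_c$ and $s=\nu_\rho[\eta_0>0]$. Assertion i) of Proposition \ref{main} reads $w(\rho-s)=\rho(\rho+ws)$, which gives the formula for $s$. It follows that $\Phi(\rho)=(1+w)\rho/(1+\rho)$, and (\ref{crit}) becomes $\rho_c^2+2\rho_c=w$. \qed

\subsubsection{Proof of Theorem \ref{th3}}

We use a single marker, at position $X$. Expectations refer to a stationary law of the finite Markov chain $(\eta,X)$, whose first marginal is $\mu_{L,N}$. Let $G$ be the Green function of the torus, with $\Delta G=1/L-\delta_0$ and $\sum_zG(z)=0$. Its properties are listed in the Appendix. Define
\begin{gather*}
S=\sum_x\one\{\eta_x>0\},\qquad Q=\sum_x\eta_x^2,\qquad R=\sum_x\eta_x^3,\qquad\Xi=2N+wS-wL,\\
Y=\sum_{x,y}G(x-y)\eta_x\eta_y,\qquad A=\sum_yG(y-X)\eta_y .
\end{gather*}
We take $h=G$ and $\zeta=\delta_X$ in (\ref{path}). The terms of order zero and one in $c$ are
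\begin{align}
\tfrac L2\,\Lcal Y&=N^2-wLN+w(N+L-1)S-Q,\label{LY}\\
L\,\Lcal A&=\Xi-2\eta_X+wL\,\one\{\eta_X=0\}.\label{LA}
\end{align}
With $B=N+L-1$ and $P=N^2+2N(L-1)-wL(L-1)$, equation (\ref{LY}) can be rewritten as
\begin{equation}\label{Xi}
\Xi=\frac{Q+P}B+\frac L{2B}\,\Lcal Y .
\end{equation}
At $N=\rho_cL$ the polynomial $P$ equals $\rho_c^2L$. Hence $0\le P\le CL$ at $N=N_c$.

\medskip\noindent\emph{a)} The bound $m_L=o(L)$ follows from (\ref{lln}). By (\ref{Xi}), $\E\,\Xi\ge0$ at $N=N_c$. Since $\E S$ is non-decreasing in $N$, we get $\E\,\Xi\ge2(N-N_c)$ for $N\ge N_c$. Then (\ref{LA}) gives
\[
\E M_L\ge\E\eta_X\ge N-N_c .
\]
In an ordered coupling of $\mu_{L,N_c}$ and $\mu_{L,N}$ the maxima differ by at most $N-N_c$. So the variable $M_L-(N-N_c)$ has a positive part with mean at most $m_L$. Its mean is non-negative, and (\ref{onset}) follows. For $N\le N_c$ monotonicity gives $\E M_L\le m_L$.

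\medskip\noindent\emph{b) The upper bound.} From now on $d\ge3$ and $N=N_c$. By (\ref{flat}),
\begin{equation}\label{off}
\E[\eta_y\eta_z]\le wN/L\le C\qquad\mbox{for }y\ne z .
\end{equation}
Let $T(x,y,z)$ be the expected time until two of three independent rate one walks, started at $x,y,z$, first meet. We use the test function
\[
W=\sum_{x,y,z}T(x,y,z)\,\eta_x\eta_y\eta_z .
\]
Since $T$ vanishes when two arguments coincide, $W$ is a sum over ordered triples of distinct particles. Under jumps of whole piles, a triple on three different sites contributes $-1$ to $\Lcal W$, and any other triple contributes zero. When a particle is chipped off, it can occupy any of the three places in a triple. Writing $\Delta_1$ for the Laplacian in the first variable, we get
\[
\Lcal W=-(N^3-3NQ+2R)+3w\sum_{x,y,z}\Delta_1T(x,y,z)\,J(x,y,z),
\]
where $J(x,y,z)=\one\{\eta_x>0\}\,(\eta_y-\delta_{xy})(\eta_z-\delta_{xz})\,\one\{y\ne z\}$.

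We have $J\ge0$, and $\E J\le C$ by (\ref{off}). Lemma \ref{three} in the Appendix therefore allows us to replace $3\Delta_1T$ by $\frac L2(\delta_{xy}+\delta_{xz})-1$, with an error $O(L^2\ell^2\log\ell)$ in the mean. The resulting sums are
\[
\sum\tfrac L2(\delta_{xy}+\delta_{xz})J=L(N^2-NS-Q+N),\qquad\sum J=S(N^2-2N-Q)+2N .
\]
Collecting terms,
\[
0=\E\,\Lcal W=\E\Big[-2R+Q\,\Xi-N\big(N^2-wLN+w(N+L)S-Q\big)\Big]+O(L^2\ell^2\log\ell).
\]
By (\ref{LY}) the inner bracket has mean $w\,\E S=O(L)$. We insert (\ref{Xi}) and use $PQ/B\le CL^2$ to get
\begin{equation}\label{cubic}
2\,\E R=\frac1B\,\E Q^2+\frac L{2B}\,\E[Q\,\Lcal Y]+O(L^2\ell^2\log\ell).
\end{equation}

By Cauchy--Schwarz $Q^2\le NR\le BR$, so the first term on the right is at most $\E R$. For the second, write $G(0)Q=Y-Y'$, where $Y'$ is the part of $Y$ with $x\ne y$. By (\ref{off}) and (\ref{green}), $\E|Y'|\le CL\ell^2$, and by (\ref{LY}), $|\Lcal Y|\le CL$. Moreover $2\,\E[Y\Lcal Y]\le\E\,\Lcal(Y^2)=0$. Hence
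\[
G(0)\,\E[Q\,\Lcal Y]\le\E|Y'\Lcal Y|\le CL^2\ell^2 .
\]
We conclude from (\ref{cubic}) that $m_L^3\le\E M_L^3\le\E R\le CL^2\ell^2\log\ell$. This is the upper bound in (\ref{window}).

\medskip\noindent\emph{The lower bound.} Let $Z=A-Y/(2B)$. By (\ref{LA}) and (\ref{Xi}),
\[
L\,\Lcal Z=\frac{Q+P}B+wL\,\one\{\eta_X=0\}-2\eta_X .
\]
This has mean zero and only the last term is negative, so
\begin{equation}\label{drift}
\E|\Lcal Z|\le\frac{4m_L}L,\qquad\P[\eta_X=0]\le\frac{2m_L}{wL}\longrightarrow0 .
\end{equation}
Consider the function equal to $\E[\eta_{X+z}+u(\eta_{X+z})]$ for $z\ne0$ and to $\E e(\eta_X)\le w$ at $z=0$. The term of order one in $c$ in (\ref{path}) shows that its even part is harmonic, hence constant. So $\E\eta_{X+z}\le w$ for $z\ne0$. Together with $Q/B\le M_L$, (\ref{green}) and the bound on $\E|Y'|$, this gives $\E|Z|\le C(m_L+\ell^2)$. For large $L$ we can therefore choose $k\le C(m_L+\ell^2)$ such that the event
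\[
\mathcal E=\{|Z|\le k-1,\ \eta_X>0\}
\]
has probability at least $1/2$.

On $\mathcal E$ a particle is chipped off the site $X$ at rate $w$. By (\ref{grad}) this decreases $A$ by $1-1/L$ and changes $Y$ by at most $2(N-1)(1-1/L)$. So $Z$ jumps by at least $(L-1)/B\ge1/C$. Let $f(s)=f_k(|s|)$, with $f_k$ as in the proof of Lemma \ref{stat}. This function is convex, equals $s^2$ on $[-k,k]$, and has $|f'|\le2k$. Hence
\[
0=\E\,\Lcal f(Z)\ge\E\big[f'(Z)\Lcal Z\big]+w\Big(\frac{L-1}B\Big)^2\P[\mathcal E]\ge-2k\,\E|\Lcal Z|+\frac1C .
\]
With (\ref{drift}) we obtain $m_L(m_L+\ell^2)\ge L/C$, which is the lower bound in (\ref{window}). \qed

\subsection{Coarsening}

\subsubsection{Proof of Theorem \ref{th4}}

Put $r=\rho\wedge\rho_c$, $c=\rho-r$ and $\xi=\eta-c\zeta$. Suppose first that the initial data are bounded. By ergodicity (\ref{hyp}) holds for any $\eps\to0$, so Proposition \ref{main} and (\ref{rr}) apply.

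\medskip\noindent\emph{The fluid.} Observe $(\eta,\eta^*)$ at an exponential time of rate $\eps\to0$. Every limit point of its law is a stationary translation invariant coupling of $\nu_r$ with itself. By Lemma \ref{stat}\,a) it is concentrated on the diagonal. The variables $\eta_0^*(t)$ have a common integrable law, so the mean of $(\eta^*_0-\eta_0)^+$ at the observation time tends to zero. By (\ref{contr}),
\begin{equation}\label{fluid}
\E\big(\eta_0^*(t)-\eta_0(t)\big)^+\to0\qquad\mbox{as }t\to\infty .
\end{equation}

\medskip\noindent\emph{The large piles.} We claim that
\begin{equation}\label{point}
\E\,\xi_0(t)^2=o(a_t).
\end{equation}
The function $a_t$ is increasing and regularly varying with positive index (see the Appendix). Assertion ii) of Proposition \ref{main} with $\eps=1/t$ thus gives $\frac1t\int_0^{2t}\E\xi_0(s)^2ds=o(a_t)$. For fixed $\delta\in(0,1)$ there are consequently times $s_-\in[(1-\delta)t,t]$ and $s_+\in[t,(1+\delta)t]$ with $\E\xi_0(s_\pm)^2=o(a_t)$.

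For $c'\ge0$ let $\psi(t)=\E(\eta_0(t)+c'\zeta_0(t))^2$. Then $\psi(s_\pm)=(c+c')^2a_{s_\pm}+o(a_t)$. The field $\eta+c'\zeta$ is non-negative, so (\ref{duh}) yields $\psi(t')\ge\psi(s)-Ca_{t'-s}$ for all $s\le t'$. Hence
\[
(c+c')^2a_{(1-\delta)t}-Ca_{\delta t}-o(a_t)\le\psi(t)\le(c+c')^2a_{(1+\delta)t}+Ca_{\delta t}+o(a_t).
\]
Letting $t\to\infty$ and then $\delta\to0$ gives $\psi(t)/a_t\to(c+c')^2$. Both sides are quadratic polynomials in $c'$, so the convergence extends to $c'=-c$. This is (\ref{point}).

\medskip\noindent\emph{Conclusion.} The variable $\eta_0(t)-\eta_0^*(t)-c\zeta_0(t)$ has mean zero. The mean of its negative part is at most
\[
\E\big(\eta_0^*(t)-\eta_0(t)\big)^++\E\big[\eta_0^*(t)\one\{\zeta_0(t)>0\}\big]+\sqrt{q_t\,\E\xi_0(t)^2}.
\]
The first term tends to zero by (\ref{fluid}), and the second because $q_t\to0$. The third tends to zero by (\ref{point}), since $q_ta_t$ is bounded. This proves (\ref{coarse}) for bounded data.

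For general data let $\eta^k$ start from $\eta(0)\wedge k$, which is ergodic with mean $\rho_k\uparrow\rho$. Independently of $\eta(0)$, couple $\eta^*(0)$ with a smaller configuration $\eta^{*,k}(0)$ of law $\nu_{\rho_k\wedge\rho_c}$, as in Lemma \ref{stat}\,a). At all times $\eta^k\le\eta$ and $\eta^{*,k}\le\eta^*$, and both differences have mean at most $\rho-\rho_k$. The upper limit of the expectation in (\ref{coarse}) is therefore at most $3(\rho-\rho_k)$, and we let $k\to\infty$. \qed

\subsubsection{Proof of Corollary \ref{cor}}

a) Apply Theorem \ref{th4} to each spatially ergodic component of $\nu\in\mathcal I$. The process started from $\nu$ converges in law to a mixture of the $\nu_\rho$, $\rho\le\rho_c$, and by stationarity this mixture is $\nu$.

b) For every $\delta>0$, Markov's inequality, (\ref{coarse}) and the integrability of $\eta_0^*$ give
\[
\P\big[|\eta_0(t)-(\rho-\rho_c)\zeta_0(t)|>\delta/q_t\big]=o(q_t).
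\]
The claim now follows from (\ref{bglaw}). \qed

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{theorem}{0}

We collect here the facts about random walks used in the proofs.

\medskip\noindent\emph{Coalescing walks on $\Z^d$.} Besides (\ref{qt}), Bramson and Griffeath \cite{bg} proved that for $x>0$
\begin{equation}\label{bglaw}
\lim_{t\to\infty}\P\big[q_t\,\zeta_0(t)>x\ \big|\ \zeta_0(t)>0\big]=\begin{cases}e^{-\pi x^2/4}&\mbox{if }d=1,\\ e^{-x}&\mbox{if }d\ge2.\end{cases}
\end{equation}
The quantity $a_t$ is the expected number of sites visited up to time $t$ by a walk of rate $2D$. By \cite{de} it is asymptotic to a constant multiple of $\sqrt t$, $t/\log t$ and $t$ for $d=1$, $d=2$ and $d\ge3$, respectively. In particular $q_ta_t$ is bounded.

\medskip\noindent\emph{Walks on the torus, $d\ge3$.} Let $p_t$ be the transition kernel of the rate one walk on $\Lambda_L$. We use the classical bounds
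\begin{equation}\label{heat}
\|p_t-1/L\|_1\le Ce^{-t/(C\ell^2)},\qquad\|\Delta p_t\|_1\le\frac C{1+t}\,e^{-t/(C\ell^2)},\qquad G(0)\le C,
\end{equation}
where $\|\cdot\|_1$ is the sum of absolute values and $G=\int_0^\infty(p_t-1/L)\,dt$.

The expected hitting time of $0$ from $z$ is $L(G(0)-G(z))$, which equals $L-1$ for $|z|=1$. By the triangle inequality for hitting times, for $|y|=1$ and all $z$,
\begin{equation}\label{grad}
|G(z+y)-G(z)|\le G(0)-G(y)=1-1/L .
\end{equation}
Since $G$ is positive definite, $|G|\le G(0)$. Therefore
\begin{equation}\label{green}
\frac13\le G(0)\le C,\qquad\sum_z|G(z)|\le C\ell^2 .
\end{equation}
The hitting time formula also gives $\max T\le CL$.

\begin{lemma}\label{three}
For $d\ge3$,
\[
\sum_{x,y,z}\Big|3\Delta_1T(x,y,z)-\frac L2(\delta_{xy}+\delta_{xz})+1\Big|\le CL^2\ell^2\log\ell .
\]
\end{lemma}

\begin{proof}
Let $T_0=-\frac L6\big(G(x-y)+G(y-z)+G(x-z)\big)$, so that $3\Delta_1T_0=\frac L2(\delta_{xy}+\delta_{xz})-1$. Put $\mathbf\Delta=\Delta_1+\Delta_2+\Delta_3$ and $\sigma=\mathbf\Delta(T-T_0)$. Up to an additive constant, $T-T_0=-\int_0^\infty e^{t\mathbf\Delta}\sigma\,dt$. By (\ref{heat}),
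\[
\|\Delta_1(T-T_0)\|_1\le\|\sigma\|_1\int_0^\infty\|\Delta p_t\|_1\,dt\le C\|\sigma\|_1\log\ell .
\]
It remains to show that $\|\sigma\|_1\le CL^2\ell^2$.

We have $\mathbf\Delta T_0=-1+\frac L3(\delta_{xy}+\delta_{yz}+\delta_{xz})$. Further, $\mathbf\Delta T=-1$ at distinct points, and
\[
\mathbf\Delta T(x,x,z)=-1+\tau(z-x),\qquad\mbox{where}\quad\tau(z)=1+2\sum_yp(y)T(y,0,z).
\]
So $\sigma$ vanishes at distinct points, and by symmetry
\[
\|\sigma\|_1\le L^2+3L\sum_z|\tau(z)-L/3| .
\]
Since $\mathbf\Delta T$ sums to zero, the average of $\tau$ over $\Lambda_L$ is $\frac L3+\frac2{3L}$. It therefore suffices to prove that, for each $y$,
\begin{equation}\label{osc}
\frac1{L^2}\sum_{z,z'}|T(y,0,z)-T(y,0,z')|\le C\ell^2 .
\end{equation}

Take $z,z'$ independent and uniform. Couple two walks started from $z$ and $z'$ so that in each coordinate they move independently until they agree, and together afterwards. They coincide from a time $t_*$ on, with $\E t_*\le C\ell^2$. Run two further independent walks from $y$ and $0$. The two meeting times in (\ref{osc}) are equal unless one of the coupled walks meets one of the other two before $t_*$.

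Condition on $z'-z$ and on the increments of all four walks. This leaves $z$ uniform. If there are $n$ jumps in total up to time $t_*$, then at most $4(n+1)$ values of $z$ produce such a meeting. As $\E n\le4\,\E t_*$, the meeting has probability at most $C\ell^2/L$. By the strong Markov property at the first such meeting, the difference of the two meeting times has conditional absolute mean at most $\max T\le CL$. This proves (\ref{osc}).
\end{proof}

\end{document}
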